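# Exact Rates for Nonmetric Multidimensional Scaling

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nonmetric multidimensional scaling, also called ordinal embedding, reconstructs $n$ points in $\mathbb R^d$ from the order of their distances. How precisely this order determines the points has been asked since the 1960s. For a random sample, the available error bounds are no better than $n^{-1/d}$. We determine the exact rate. When all distances are ranked, every order-preserving embedding has root mean squared error $O(n^{-3})$ with high probability. When only distances from a common point are compared, the error is $O(n^{-2})$. Both rates hold in every fixed dimension, and no method based on the comparisons can improve on them. The largest error over the points has the same exponents. A relaxation of the order constraints leads to an estimator that attains these rates in polynomial time. The main step transfers a population-level stability property to the sample by means of hypergraph containers.

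## 1 Introduction

In psychometrics, ecology and machine learning, dissimilarities are often measured on a scale whose only reliable feature is its order. Shepard (1962) and Kruskal (1964) proposed representing such data by points whose distances follow the same order. Shepard (1966) observed in simulations that these inequalities determine a random configuration very accurately, even for small $n$. This raised the question of how fast the remaining freedom vanishes.

Several answers have been obtained. Kleindessner and von Luxburg (2014) proved that order-preserving embeddings converge to the truth, up to a similarity, as the points become dense. Arias-Castro (2017) gave rates in terms of the covering radius $\rho_n$ of the points: $O(\rho_n)$ when all distances are ranked, and $O(\sqrt{\rho_n})$ for triplet comparisons. On the line, Ellenberg and Jain (2019) improved the triplet bound to $\rho_n^{1-o(1)}$. They showed that this is optimal for worst-case points and examined higher dimensions numerically. Jain, Jamieson and Nowak (2016) treated a different model, with noisy triplets and a known link. Since $\rho_n\gtrsim n^{-1/d}$, the covering-radius bounds deteriorate with the dimension. To our knowledge, the true rate for a random sample has not been determined in any dimension.

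Our formulation parallels the work of Wang, Zhang, Zhang, Huang and Ma (2024) on transformation regression. Extending Han (1987), they remove an unknown monotone transformation by maximizing a rank objective over a very flexible class. They also replace its indicator by a difference of two ReLUs. The order constraints and their relaxation can be written in these two forms for latent coordinates, a problem they do not consider. The usual uniform deviation bounds for rank objectives do not suffice here. There are $nd$ free parameters and only $n$ independent points, and we need to detect discordant fractions as small as $n^{-3}$.

We make three contributions. First, we prove that every maximizer of the rank objective has error $O(n^{-3})$ for full rankings and $O(n^{-2})$ for triplets. Second, we prove matching lower bounds. Third, we attain the rates with a small exhaustive search followed by $O(\log n)$ linear programs. The upper bound uses the container theorem of Balogh, Morris and Samotij (2015) and Saxton and Thomason (2015). The closest result in spirit is that of Conlon and Gowers (2017), who showed that maps preserving exact additive relations on a sparse random subset of a finite abelian group are affine.

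## 2 Methods

### 2.1 Transformation Model for Dissimilarities

Let $X=(X_1,\dots,X_n)$ be unobserved points in $\mathbb R^d$, with $d\ge1$ fixed and known. We consider two models, indexed by the number $k$ of points in a typical comparison:
$$
k=4:\quad Y_{ij}=D(|X_i-X_j|),\qquad\qquad k=3:\quad Y_{ij}=D_i(|X_i-X_j|).
$$
The functions $D$ and $D_i$ are unknown and strictly increasing. For $k=4$, any two entries are *comparable*. For $k=3$, entries are comparable when they lie in the same row. The data are the outcomes of all these comparisons.

A *similarity* is a map $Tx=\lambda Ox+b$ with ratio $\lambda>0$ and $O$ orthogonal. Similarities preserve the data, so we assess a configuration $Z\in(\mathbb R^d)^n$ by
$$
e_2(Z)=\inf_T\Big(\frac1n\sum_i|TZ_i-X_i|^2\Big)^{1/2},\qquad e_\infty(Z)=\inf_T\max_i|TZ_i-X_i|.
$$

### 2.2 Rank Estimation

With the sum running over comparable entries, define
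$$
U_n(Z)=\sum I(Y_{ij}>Y_{lm})\,I(|Z_i-Z_j|>|Z_l-Z_m|),\qquad \hat Z\in\arg\max_Z U_n(Z).
$$
The true configuration satisfies every comparison. The maximizers are therefore exactly the order-preserving embeddings.

### 2.3 Double ReLU Relaxation

Let $S_\omega(u)=(u/\omega+1/2)_+-(u/\omega-1/2)_+$ be the double ReLU function of Wang et al. (2024). We use the shifted objective
$$
U_{n,\omega}(Z)=\sum I(Y_{ij}>Y_{lm})\,S_\omega\big(|Z_i-Z_j|^2-|Z_l-Z_m|^2+3\omega/2\big).
$$
Unlike a sigmoid, $S_\omega$ reaches its maximum, exactly on $[\omega/2,\infty)$. Hence $Z$ maximizes $U_{n,\omega}$ if and only if
$$
|Z_i-Z_j|^2-|Z_l-Z_m|^2\ge-\omega\quad\text{for all comparable }Y_{ij}>Y_{lm}.\tag{1}
$$
For $\omega\ge0$, we call $Z$ *$\omega$-concordant* if (1) holds. The tolerance $\omega$ absorbs the error of linearizing the constraints. Collapsed configurations also satisfy (1), so we use the relaxation only near a preliminary estimate.

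### 2.4 Implementation

**Algorithm 1.** The input is the set of comparisons and a small rational constant $\delta^{(0)}>0$.

1. Take the first $m=\lceil\sqrt{\log n}\rceil$ objects as anchors. Search the grid $(m^{-4}\mathbb Z\cap[0,1])^d$ for positions that strictly satisfy their triplet comparisons. Rescale these positions to have diameter in $[1,2]$.
2. Place every other object at the position of its nearest anchor. Call the result $Z$, and set $\delta=\delta^{(0)}$.
3. By linear programming, find $Z'$ within $\delta$ of $Z$ in each coordinate that satisfies (1) with $\omega=4d\delta^2$, after the left side of (1) is linearized at $Z$.
4. Replace $Z$ by $Z'$, rounded to multiples of $\delta^2$. If $\delta^2\le n^{1-k}$, return $\tilde Z=Z$. Otherwise halve $\delta$ and go to step 3.

If the search or a linear program has no solution, the algorithm returns an arbitrary configuration.

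## 3 Statistical Properties

### 3.1 Identifiability

**Condition 1.** The points are i.i.d. on a bounded, connected, open set $\Omega\subset\mathbb R^d$. Their law $P$ has a density bounded above and away from zero on $\Omega$.

Neither the density nor the boundary needs to be smooth. Condition 1 is assumed throughout, and $n$ is sufficiently large. Unless stated otherwise, the positive constants $c,C$ depend only on $\Omega$ and the density bounds.

**Lemma 1.** *For every $\delta>0$ there is $\rho>0$ with the following property. Let $x_1,\dots,x_m\in\Omega$ be a $\rho$-net of $\Omega$. Suppose that $|x_i-x_j|<|x_i-x_l|$ implies $|z_i-z_j|<|z_i-z_l|$ for all distinct $i,j,l$, where $z_i\in\mathbb R^d$. Then some similarity $T$ satisfies $\max_i|Tz_i-x_i|\le\delta$.*

Lemma 1 is a form of the known consistency results. To go further, we need a local statement about near ties. For $x=(x_1,\dots,x_k)$ and $v=(v_1,\dots,v_k)$, put
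$$
Q(x)=|x_1-x_2|^2-|x_{k-1}-x_k|^2,\qquad L(x;v)=\sum_{j=1}^k\nabla_jQ(x)\cdot v_j .
$$
Then $Q(x+\delta v)=Q(x)+\delta L(x;v)+\delta^2Q(v)$. An $\omega$-concordant $Z$ satisfies
$$
\operatorname{sgn}(Q(X_I))\,Q(Z_I)\ge-\omega\quad\text{for every $k$-tuple $I$ of distinct indices}.\tag{2}
$$
A tuple is *$r$-separated* if its points are at mutual distance at least $r$. Let $\mathcal S$ be the space of infinitesimal similarities $s(x)=b+\lambda x+Ax$, with $\lambda\in\mathbb R$ and $A$ skew-symmetric.

**Lemma 2.** *Fix $\theta>0$. The following holds for all sufficiently small $\varepsilon>0$ and all $w\in(0,\varepsilon]$. Let $V$ assign measurably to each point of $\Omega$ a nonempty finite subset of the closed unit ball. Call an $\varepsilon$-separated $x\in\Omega^k$ discordant if $\varepsilon w<|Q(x)|<w$ and*
$$
\operatorname{sgn}(Q(x))\,L(x;v)<-\varepsilon\quad\text{for some }v\in V(x_1)\times\dots\times V(x_k).
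$$
*If the discordant tuples have Lebesgue measure at most $\varepsilon w$, then some $s\in\mathcal S$ with $|s|\le1$ on $\Omega$ satisfies*
$$
P\Big\{y:\max_{u\in V(y)}|u-s(y)|>\theta\Big\}\le\theta .
$$

Thus a displacement that reverses few near ties in the population is close to a similarity. The displacement may oscillate on any scale. This matters because an embedding moves each sample point separately.

### 3.2 Convergence properties

**Theorem 1.** *Let $k\in\{3,4\}$. With probability at least $1-C/n$, every maximizer $\hat Z$ of $U_n$ satisfies*
$$
e_2(\hat Z)\le Cn^{1-k},\qquad e_\infty(\hat Z)\le n^{1-k}e^{C\sqrt{\log n}} .
$$

**Theorem 2.** *There is a constant $\delta_0>0$ such that the following holds with probability at least $1-C/n$. For every $\omega\ge0$, every $\omega$-concordant $Z$ with $\max_i|Z_i-X_i|\le\delta_0$ satisfies*
$$
e_2(Z)\le C(\omega+n^{1-k}),\qquad
e_\infty(Z)\le\min\Big\{(\omega+n^{1-k})e^{C\sqrt{\log n}},\ C(\omega+n^{1.1-k})\Big\}.
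$$

**Corollary 1.** *Algorithm 1 runs in time polynomial in $n$. If $\delta^{(0)}$ is a sufficiently small constant, then $e_2(\tilde Z)\le Cn^{1-k}$ with probability tending to one.*

### 3.3 Optimality

**Theorem 3.** *Let $Z$ be any estimator computed from the comparisons. It may be randomized and may depend on $P$. With probability at least $1-e^{-n}$,*
$$
e_\infty(Z)\ge e_2(Z)\ge cn^{1-k}.
$$

Table 1 compares these results with the earlier bounds.

*Table 1. Error for a random sample. Subpolynomial factors are omitted from the earlier bounds.*

| Comparisons | Earlier upper bound | $e_2(\hat Z)$ | $e_\infty(\hat Z)$ |
|---|---|---|---|
| All distances | $n^{-1/d}$ | $\asymp n^{-3}$ | $n^{-3+o(1)}$ |
| Triplets, $d=1$ | $n^{-1}$ | $\asymp n^{-2}$ | $n^{-2+o(1)}$ |
| Triplets, $d\ge2$ | $n^{-1/(2d)}$ | $\asymp n^{-2}$ | $n^{-2+o(1)}$ |

## 4 Discussion

Each point takes part in about $n^{k-1}$ comparisons. The reciprocal of this number is the precision with which the whole configuration is determined. The covering radius, which governs worst-case configurations on the line, greatly overstates the error for random ones.

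We have not determined the subpolynomial factor in $e_\infty$. Our constants come partly from compactness and are not explicit. The theory assumes complete and correct comparisons, and noisy or nearest-neighbor data would need a separate analysis.

## Supplementary materials

### A.1 Tools

We use three published results.

**Containers** (Balogh, Morris and Samotij, 2015, Theorem 2.2, applied to the sets spanning at least an $\eta$ fraction of the edges). For all $k,K,\eta$ there is $K'$ with the following property. Let $H$ be a $k$-uniform hypergraph with $v(H)$ vertices and $e(H)>0$ edges, and let $p\in(0,1)$. Suppose that, for $1\le l\le k$, any $l$ vertices lie together in at most $Kp^{l-1}e(H)/v(H)$ edges. Then there is a map $R\mapsto\mathcal C(R)$ such that every independent set $\mathcal I$ has a subset $R$ with
$$
|R|\le K'p\,v(H),\qquad \mathcal I\setminus R\subset\mathcal C(R),\qquad e(H[\mathcal C(R)])\le\eta\, e(H).
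$$

**Suen's inequality** (Janson, 1998, Theorem 3). Let each indicator $I_J$ depend on a subset of a family of independent variables. Write $J\sim J'$ if $J\ne J'$ and their subsets meet. Put $\mu=\sum\mathbb EI_J$, $\Gamma=\sum_{\{J,J'\}:J\sim J'}\mathbb EI_JI_{J'}$ and $\tau=\max_J\sum_{J'\sim J}\mathbb EI_{J'}$. Then
$$
\Pr\Big(\sum I_J=0\Big)\le\exp\Big(-\min\Big\{\frac{\mu^2}{8\Gamma},\frac{\mu}{6\tau},\frac\mu2\Big\}\Big).
$$

**Sign patterns** (Warren, 1968). If $M\ge N$, then $M$ quadratic polynomials in $N$ variables have at most $(8eM/N)^N$ sign patterns without zeros.

We also use two elementary facts. As a function of one point $x_l$, $Q$ is either affine or a constant plus or minus a squared distance. On $r$-separated tuples, $|\nabla_lQ|\ge2r$. Hence, for any values of the other points,
$$
\operatorname{Leb}\{x_l\in\Omega:\ x\text{ is $r$-separated},\ |Q(x)|<t\}\le C_rt.\tag{3}
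$$
Let $\mathcal D$ be the open set of $k$-tuples of distinct points of $\Omega$. For $F\in C_c(\mathcal D)$ and any $l$,
$$
\frac1w\int F(x)\,I\{0<\pm Q(x)<w\}\,dx_l\quad\text{converges uniformly as }w\downarrow0.\tag{4}
$$
The limit is continuous and is the same for both signs. To see this, use a partition of unity and take $Q$ as one coordinate of $x_l$. Integrating the limit over the other points gives $\int F\,d\nu$, where $\nu$ is surface measure on $\{Q=0\}\cap\mathcal D$ divided by $|\nabla Q|$. In particular, the one-point marginals of $F\,d\nu$ have continuous densities.

### A.2 Proof of Lemma 1

The outline follows Kleindessner and von Luxburg (2014) and Arias-Castro (2017). The use of adjacent simplices goes back to Beckman and Quarles (1953).

Suppose there are counterexamples with $\rho\to0$. Normalize each $z$ to have diameter one and $z_1=0$.

Let $a\neq b$ and $t=\max\{|x_a-x_b|,\rho\}$. By connectedness, there are net points $y_l$ with $\big||y_l-x_a|-10^lt\big|\le t$ for $1\le l\le M=\lfloor\log_{10}(\operatorname{diam}\Omega/(3t))\rfloor$. For $l<l'$,
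$$
|y_l-y_{l'}|>|y_l-x_a|>|x_b-x_a|.
$$
Both are triplet comparisons, so the images of the $y_l$ are more than $|z_a-z_b|$ apart. A volume bound gives $|z_a-z_b|\le CM^{-1/d}$ for small $t$.

Along a subsequence, the sets $\{(x_i,z_i)\}$ therefore converge in Hausdorff distance to the graph of a continuous map $f$ on $\bar\Omega$, whose image has diameter one. By continuity, for points of $\Omega$,
$$
|x-y|\le|x-y'|\ \Longrightarrow\ |f(x)-f(y)|\le|f(x)-f(y')|.\tag{5}
$$
We reach a contradiction by showing that $f$ is a similarity.

If $d=1$, then $f(x)$ is equidistant from $f(x-t)$ and $f(x+t)$. Either it is their midpoint or these two values coincide. In the second case (5) makes all three equal. So $f$ preserves midpoints and is affine.

If $d\ge2$, fix a small ball $U$ well inside $\Omega$. For small $t$, any two points of $U$ are joined by steps of length $t$ in $\Omega$. By (5), there is a nondecreasing $g$ such that $|f(x)-f(y)|=g(t)$ whenever $x\in U$ and $|x-y|=t$.

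Two regular simplices of side $t$ on opposite sides of a common facet have apexes at distance $\kappa t$, where $\kappa=\sqrt{2+2/d}$. Their images are regular simplices of side $g(t)$, so $g(\kappa t)\in\{0,\kappa g(t)\}$. Monotonicity gives $g(\kappa t)=\kappa g(t)$.

It follows that $f$ is Lipschitz on $U$, and thus differentiable at some point. So $g(t)/t$ has a limit $\lambda$ at zero, and the scaling relation gives $g(t)=\lambda t$ for small $t$. Hence $f$ locally has the form $\lambda Ox+b$. By connectedness it has this form globally, and $\lambda>0$ because $f$ is not constant. ∎

### A.3 Proof of Lemma 2

Suppose there are counterexamples $(\varepsilon_m,w_m,V_m)$ with $\varepsilon_m\to0$. We claim that any measurable selections $v_m(y)\in V_m(y)$ have a subsequence converging in $P$-probability to an element of $\mathcal S$. For a vector field $v$, write $Lv(x)=L(x;v(x_1),\dots,v(x_k))$. Put $d\nu_m=w_m^{-1}I\{|Q|<w_m\}\,dx$.

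*Step 1: a two-sided bound.* Fix $0\le\phi\in C_c(\mathcal D)$. The hypothesis and (3) give
$$
\int\phi\,\big(\operatorname{sgn}(Q)Lv_m\big)_-\,d\nu_m\le C_\phi\varepsilon_m
$$
for large $m$. Also $\int\phi\operatorname{sgn}(Q)Lv_m\,d\nu_m\to0$. Indeed, in the term containing $v_m(x_j)$ we may integrate first over another point, and the two signs cancel in the limit by (4). Therefore
$$
\int\phi\,|Lv_m|\,d\nu_m\to0.\tag{6}
$$

*Step 2: the weak limit.* Pass to a subsequence converging weakly in $L^2(\Omega)$ to some $s$, with $|s|\le1$. By (4) and (6), $\int F\,Ls\,d\nu=0$ for all $F\in C_c(\mathcal D)$.

Since $Q$ is translation invariant, the same identity holds for a mollification $\bar s$ of $s$ on any ball compactly contained in $\Omega$. Thus $L\bar s=0$ on all ties of distinct points in that ball. For unit vectors $u,u'$ and small $t$, we obtain
$$
u\cdot(\bar s(y+tu)-\bar s(y))=u'\cdot(\bar s(y+tu')-\bar s(y)).
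$$
For $k=4$, this follows by letting $h\to0$ in the tie $(y+tu,\,y,\,y+h,\,y+h+tu')$.

The terms of order $t$ show that the symmetric part of $\nabla\bar s(y)$ is a multiple $\lambda(y)$ of the identity. The terms of order $t^2$, with $u'=-u$, show that $\partial_u\lambda=0$. So $\lambda$ is constant and $\bar s(y)-\lambda y$ has zero symmetric gradient, which means that $\bar s\in\mathcal S$ on the ball. Since $\mathcal S$ is finite-dimensional and $\Omega$ is connected, $s\in\mathcal S$.

*Step 3: strong convergence.* Put $u_m=v_m-s$. We have $Ls=2\lambda Q$, and $Lu_m$ is bounded. Hence (6) gives $\int\phi\,(Lu_m)^2d\nu_m\to0$.

Expand the square. In a cross term involving $u_m(x_j)$ and $u_m(x_{j'})$, integrate first over a third point, which exists because $k\ge3$. By (4), the resulting kernels in $(x_j,x_{j'})$ converge uniformly to a bounded kernel. That kernel defines a compact operator on $L^2(\Omega)$. Since $u_m\to0$ weakly, the cross term tends to zero.

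The diagonal terms are nonnegative, so each tends to zero. The first gives $\int u_m^\top A_\phi u_m\,dx_1\to0$, where $A_\phi$ is the continuous density of the first marginal of $\phi\,\nabla_1Q\,\nabla_1Q^\top d\nu$.

For every $y\in\Omega$, there are ties with $x_1=y$ and with $\nabla_1Q=2(x_1-x_2)$ in any direction. We can therefore choose $\phi$ so that $A_\phi$ is positive definite near $y$. Thus $u_m\to0$ locally in $L^2$, which proves the claim.

*Step 4: all selections.* Take selections $v_m\to s$. Let $v_m'(y)$ be an element of $V_m(y)$ farthest from $s(y)$, and pass to a subsequence with $v'_m\to s'\in\mathcal S$. Cut $\Omega$ by a hyperplane, and apply the claim to the selections equal to $v_m$ on one side and $v_m'$ on the other. The limit is affine and agrees with each of $s$ and $s'$ on an open set. So $s=s'$, which contradicts the choice of the counterexamples. ∎

### A.4 From the population to the sample

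Write $B_Z(a)=\{i:|Z_i-X_i|>a\}$ and $\beta_Z(a)=|B_Z(a)|/n$.

**Lemma 3.** *For every $\theta\in(0,1)$ there are $\varepsilon_1,\delta_1,C_2>0$ with the following property. For each fixed $\delta\in[C_2n^{1-k},\delta_1]$, with probability at least $1-Ce^{-cn}$, every $\varepsilon_1\delta$-concordant $Z$ with $\beta_Z(\delta)\le\varepsilon_1$ admits a similarity $T$ of ratio $e^{O(\delta)}$ such that*
$$
\beta_{TZ}(3\theta\delta)\le2\theta .
$$
*The constants may depend on $\theta$.*

*Proof.* Take a small $\varepsilon$ from Lemma 2. Require $\delta_1\le\varepsilon/48$ and $\varepsilon_1<\min\{\varepsilon/6,\theta/2\}$, and put $w=\varepsilon\delta/36$.

*The hypergraph.* Let $\mathcal N$ be a finite net of the unit ball. Choose it so that rounding to $\mathcal N$ moves each vector by at most $\theta$ and changes $L$ by at most $\varepsilon/12$.

Consider the $N$ grid cubes of side $h$ contained in $\Omega$. We take $h$ as small as needed in terms of $n$ and $\delta$, and no constant depends on $h$. In particular, $Nh^d\asymp1$, and with probability at least $1-e^{-n}$ the sample points lie in distinct cubes of this family.

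The vertices of $H$ are the pairs consisting of a cube center and a label in $\mathcal N$. A set of $k$ vertices is an edge if, in some ordering $(x_j,v_j)_{j\le k}$,
$$
x\text{ is }\tfrac\varepsilon2\text{-separated},\qquad \tfrac{\varepsilon w}2<|Q(x)|<2w,\qquad \operatorname{sgn}(Q(x))L(x;v)<-\tfrac\varepsilon2 .
$$
By (3), any $l<k$ vertices lie in at most $CwN^{k-l}$ edges. Any $k$ vertices lie in at most one.

Every $\varepsilon$-separated tuple of centers in the displayed range of $Q$ carries an edge: round $v_1=-\operatorname{sgn}(Q)\nabla_1Q/|\nabla_1Q|$ and $v_2=\dots=v_k=0$. By (3) and (4), $e(H)\asymp wN^k$ if $\delta_1$ is small.

The container theorem thus applies with $p=w^{-1/(k-1)}/N$ and any fixed $\eta$. For any fixed $\gamma>0$, a large $C_2$ ensures
$$
|R|\le Cw^{-1/(k-1)}\le\gamma n .
$$

*An embedding gives an independent set.* For $i\notin B_Z(\delta)$, let $v_i=(Z_i-X_i)/\delta$, and round $(X_i,v_i)$ to a vertex. Suppose a tuple $I$ of these vertices formed an edge. For small $h$, we would have $0<|Q(X_I)|<3w$ and $\operatorname{sgn}(Q(X_I))L(X_I;v_I)<-\varepsilon/3$. Then
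$$
\operatorname{sgn}(Q(X_I))\,Q(Z_I)\le3w-\varepsilon\delta/3+4\delta^2\le-\varepsilon\delta/6,
$$
contrary to (2).

*The structure of a container.* Given a container $\mathcal C$, let $V(y)$ be the set of its labels over the cube containing $y$. Let $E_0\subset\Omega$ be the set of points without a label, and put $V=\{0\}$ there.

Suppose that $P(E_0)\le3\varepsilon_1$. By (3), the discordant tuples with a point in $E_0$ have measure at most $C\varepsilon_1w$. Every other discordant tuple lies over an edge of $H[\mathcal C]$, so those tuples have measure at most $C\eta w$. We choose $\varepsilon_1$ and $\eta$ to make the total at most $\varepsilon w$.

Lemma 2 then gives $s\in\mathcal S$ and a set $E_1$ with $P(E_1)\le\theta$, outside which all labels are within $\theta$ of $s$. If $P(E_0)>3\varepsilon_1$, put $E_1=\emptyset$.

*A union bound.* We argue as in sample compression (Littlestone and Warmuth, 1986). Fix $J\subset[n]$ with $|J|\le\gamma n$, and fix a label for each $j\in J$. Together with $(X_j)_{j\in J}$, these determine a vertex set $R$. If $R$ has a container, they also determine $E_0$ and $E_1$.

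The remaining points are independent of these sets. By Hoeffding's inequality, their counts in $E_0$ and $E_1$ are within $\varepsilon_1n/2$ of the conditional means, except with probability $4e^{-\varepsilon_1^2n/2}$. For a sufficiently small $\gamma\le\theta/4$, there are at most $e^{\varepsilon_1^2n/4}$ choices of $J$ and labels. So these count bounds hold for all choices at once, with the required probability.

Now take the subset $R$ of the independent set given by $Z$, with index set $J$. If $i\notin J\cup B_Z(\delta)$, its vertex lies in $\mathcal C(R)$, so $X_i\notin E_0$. Hence $(n-|J|)P(E_0)\le3\varepsilon_1n/2$, which gives $P(E_0)\le3\varepsilon_1$.

Discard $J$, $B_Z(\delta)$ and the indices with $X_i\in E_1$. At most $(\gamma+\theta+3\varepsilon_1/2)n\le2\theta n$ indices are lost. Every remaining index satisfies $|v_i-s(X_i)|\le2\theta$.

Finally, write $s(y)=b+\lambda y+Ay$. Its coefficients are bounded because $|s|\le1$ on $\Omega$. For the remaining indices, the similarity $Ty=e^{-\delta\lambda}e^{-\delta A}y-\delta b$ satisfies
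$$
TZ_i-X_i=\delta(v_i-s(X_i))+O(\delta^2).
$$
This has norm at most $3\theta\delta$ if $\delta_1$ is small. ∎

### A.5 Correcting the exceptional points

**Lemma 4.** *There are constants $\beta_0\in(0,1/2)$ and $C_1\ge16$ such that the following holds with probability at least $1-C/n$. For every $a\ge n^{1-k}$ and every $a$-concordant $Z$ with $\beta=\beta_Z(a)\le\beta_0$,*
$$
\beta_Z(C_1a)\le\frac{C\beta\log(e/\beta)}{\min\{an^{k-1},\,n^{0.1}\}}.\tag{7}
$$
*The right side is read as zero when $\beta=0$.*

*Proof.* *Geometry.* Every $y\in\bar\Omega$ belongs to a tie $(y,x_2,\dots,x_k)$ of distinct points with $x_2,\dots,x_k\in\Omega$. To construct one, take $x_2\ne y$ close to $y$. For $k=4$, take another pair at the same distance. For $k=3$, take $x_3=2x_2-y$ if $y\in\Omega$. If $y\notin\Omega$, connectedness provides $x_3\in\Omega$ at the required distance from $x_2$.

Since $\nabla_kQ\ne0$, the tie can be restored by moving $x_k$ when the other points move slightly. Choose $d+1$ small balls around the vertices of a small simplex near $x_2$. Then take a finite cover of $\bar\Omega$. This gives $r>0$ and, for each $y$, balls $U_0(y),\dots,U_d(y)\subset\Omega$ from a finite collection, with two properties.

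(a) An affine function that has absolute value at most $t$ at some point of each ball has gradient of norm at most $Ct$.

(b) Let $W_2,\dots,W_k$ be i.i.d. with law $P$. For each $l$, each sign and all small $t$, the following event has probability at least $ct$:
$$
(y,W_2,\dots,W_k)\text{ is $r$-separated},\quad W_2\in U_l(y),\quad 0<\pm Q(y,W_2,\dots,W_k)<t.\tag{8}
$$

Given $B\subset[n]$, call $i\in B$ *$t$-pinned* if, for each $l$ and each sign, some sample points with indices outside $B$ satisfy (8) with $y=X_i$.

*Pinned points are accurate.* Let $B=B_Z(a)$ and $t\le a$, and let $i$ be $t$-pinned. A tuple with the negative sign gives, by (2),
$$
|Z_i-Z_{j_2}|^2\le|Z_{j_{k-1}}-Z_{j_k}|^2+a .
$$
If $a\ge1$, this already implies $|Z_i-X_i|\le Ca$.

If $a<1$, it shows that $Z_i$ is bounded. Replacing $Z_j$ by $X_j$ for $j\notin B$ then changes $Q$ by at most $Ca$. So the affine function $\ell(u)=|Z_i-u|^2-|X_i-u|^2$ is at most $Ca$ somewhere in each ball. The positive sign shows that it is also at least $-Ca$ somewhere in each ball. By continuity and (a), its gradient $2(X_i-Z_i)$ has norm at most $Ca$.

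Thus, for a large $C_1$, no index in $B_Z(C_1a)$ is $t$-pinned.

*Few points are unpinned.* Conditionally on $X_i$, the sum $\sum_{j\ne i}\min\{1,n^{-1.9}/|X_i-X_j|\}$ has independent terms in $[0,1]$ and mean at most $n^{-0.8}$. By Chernoff's bound, with probability at least $1-1/n$,
$$
\max_i\sum_{j=1}^n\min\{1,\,n^{-1.9}/|X_i-X_j|\}\le5,\tag{9}
$$
where the term $j=i$ equals one.

Let $\Lambda\in[1,n^{0.1}]$ be a power of two, and put $t=\Lambda n^{1-k}\le n^{-1.9}$. Fix $B$ of size $b\in[1,\beta_0n]$, and set
$$
m=\lceil C_3\,b\log(en/b)/\Lambda\rceil .
$$
We choose $C_3$ large and then $\beta_0$ small, so that $m\Lambda\le n$.

Fix $B'\subset B$ of size $m$, together with a ball index and a sign for each $i\in B'$. Condition on $(X_i)_{i\in B'}$, and assume that (9) holds with both indices restricted to $B'$. Let $A_i$ be the corresponding event (8). By (b) and (3), $\Pr(A_i)\asymp t$.

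If $A_i$ and $A_j$ both occur, then $\big||X_i-W_2|^2-|X_j-W_2|^2\big|<2t$. This confines $W_2$ to a slab of width $2t/|X_i-X_j|$. Applying (3) to $W_k$ gives
$$
\Pr(A_i\cap A_j)\le Ct\min\{1,\,t/|X_i-X_j|\}.
$$
These probabilities sum to at most $Cmt$ over $i,j\in B'$. The second moment inequality therefore gives $\Pr(\bigcup_iA_i)\asymp mt$. By (3), the conditional probability of this union, given all but one of the $W_l$, is at most $Cmt$.

Choose $k-1$ disjoint subsets of $[n]\setminus B$, each of size $\lfloor n/(2k)\rfloor$. For a tuple $J$ in their product, let $I_J$ indicate that $X_J\in\bigcup_iA_i$. There are $\asymp n^{k-1}$ tuples, and each meets $O(n^{k-2})$ others. In Suen's inequality,
$$
\mu\asymp m\Lambda,\qquad\Gamma\le C(m\Lambda)^2/n,\qquad\tau\le Cm\Lambda/n .
$$
Hence all $I_J$ vanish with probability at most $e^{-cm\Lambda}\le(en/b)^{-cC_3b}$. Here $c$ does not depend on $C_3$ or $\beta_0$.

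There are at most $(en/b)^b(2d+3)^b$ choices of $B$, $B'$, balls and signs. For large $C_3$, the union bound over these choices, over $b$ and over $\Lambda$ is at most $1/n$. Outside this event and the failure of (9), every $B$ has fewer than $m$ unpinned indices, hence at most $C_3b\log(en/b)/\Lambda$.

Taking the largest $\Lambda\le\min\{an^{k-1},n^{0.1}\}$ proves (7). ∎

### A.6 Proofs of Theorems 1 and 2

Put $\theta=\min\{\beta_0/2,\,1/(6C_1)\}$, and take the constants of Lemma 3. Let $\delta_0\le\delta_1/C_1$ be small. Put $\delta_*=C_4(\omega+n^{1-k})$ with $C_4$ large. We work on the event where Lemma 4 holds and Lemma 3 holds at each of the $O(\log n)$ admissible scales $C_1\delta_02^{-j}$. This event does not depend on $\omega$.

*Halving the error.* Suppose that $\delta=\delta_02^{-j}\ge\delta_*$, that $Z$ is $2\omega$-concordant, and that $\beta_Z(\delta)\le\beta_0$. For large $C_4$, Lemma 4 gives $\beta_Z(C_1\delta)\le\varepsilon_1$, and also $2\omega\le\varepsilon_1C_1\delta$. Lemma 3 at scale $C_1\delta$ then gives a similarity $T$ with
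$$
\beta_{TZ}(\delta/2)\le\beta_0 .
$$
Start at $\delta_0$ and repeat. The product of the ratios is $e^{O(\delta_0)}$, so the configurations remain $2\omega$-concordant if $\delta_0$ is small. We end with a similar copy, again called $Z$, such that $\beta_Z(\delta_*)\le\beta_0$.

*The tail.* Put $b_l=\beta_Z(C_1^l\delta_*)$ and $l_*=\lfloor\sqrt{\log_2n}\rfloor+1$. We claim that $b_l\le2^{-l^2}$ for $l\le l_*$. This is clear for $l=0$. The function $\beta\log(e/\beta)$ is increasing on $[0,1]$, so (7) gives the induction step
$$
b_{l+1}\le\frac{C(1+l^2)2^{-l^2}}{\min\{16^lC_4,\,n^{0.1}\}}\le2^{-(l+1)^2}\qquad(l<l_*).
$$
Since $2^{-l_*^2}<1/n$, we have $b_{l_*}=0$. Therefore $e_\infty(Z)\le C_1^{l_*}\delta_*$ and
$$
e_2(Z)^2\le\delta_*^2\Big(1+\sum_{l\ge0}C_1^{2l+2}2^{-l^2}\Big)\le C\delta_*^2 .
$$
If we instead start at $a=\max\{\delta_*,n^{1.1-k}\}$, each use of (7) multiplies the exceptional fraction by at most $Cn^{-0.1}\log n$. After eleven steps it is below $1/n$. So $e_\infty(Z)\le C_1^{11}a$, which completes the proof of Theorem 2.

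For Theorem 1, take $\rho$ from Lemma 1 with $\delta=\delta_0$. The sample is a $\rho$-net with probability at least $1-Ce^{-cn}$. Every maximizer of $U_n$ then has a similar copy within $\delta_0$ of $X$. Theorem 2 applies to that copy with $\omega=0$. ∎

### A.7 Proof of Corollary 1

The search examines at most $(m^4+1)^{md}=n^{o(1)}$ configurations. There are $O(\log n)$ linear programs, each with $nd$ variables, $O(n^k)$ constraints and coefficients of $O(\log n)$ bits. The running time is therefore polynomial.

Rescale $\Omega$ into the unit cube and round the true anchors to the grid. A triplet comparison can change only if its squared distances differ by at most $Cm^{-4}$. This has probability $O(m^{-4}\log m)$ for each triplet, so the search succeeds with probability tending to one.

The covering radius of the anchors tends to zero in probability. By Lemma 1, with probability tending to one, the initial $Z$ is uniformly within $\delta^{(0)}$ of a similar copy of $X$.

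Suppose inductively that $Z$ is within $\delta$ of a similar copy $X'$. Within the allowed box, the linearization error in (1) is at most $4d\delta^2$. Hence $X'$ is feasible in step 3. Any solution, after rounding, is $C\delta^2$-concordant and within $C\delta$ of $X'$.

The total movement over all iterations is $O(\delta^{(0)})$. So the ratio of the similarity from $X'$ to $X$ stays between fixed positive constants. Apply that similarity and then Theorem 2. The new $Z$ lies within $C(\delta^2+n^{1.1-k})$ of a similar copy of $X$. This is at most $\delta/2$, because $n^{(1-k)/2}/2\le\delta\le\delta^{(0)}$.

The induction therefore continues. At the last iteration $\delta^2\le n^{1-k}$, and Theorem 2 gives $e_2(\tilde Z)\le Cn^{1-k}$. ∎

### A.8 Proof of Theorem 3

Condition on any auxiliary randomness. Ties have probability zero, and the data are the signs of at most $n^k$ quadratic polynomials in $nd$ variables. By Warren's bound, the estimator has at most $(Cn^{k-1})^{nd}$ possible values.

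Fix one value $Z$ and $t\in(0,1)$. The affine images of $Z$ form a linear subspace of $\mathbb R^{nd}$ of dimension at most $d^2+d$. If $e_2(Z)<t$, then $X$ is within $t\sqrt n$ of this subspace, and $|X|\le C\sqrt n$.

Such configurations $X$ are covered by $(C/t)^{d^2+d}$ balls of radius $2t\sqrt n$. Each ball has probability at most $(Ct)^{nd}$. Summing over the values of the estimator,
$$
\Pr(e_2(Z)<t)\le(C/t)^{d^2+d}\,(Ctn^{k-1})^{nd}.
$$
For $t=cn^{1-k}$ with $c$ small, this is at most $e^{-n}$. ∎
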